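\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
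\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The arithmetic support of rigid $\cD$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a holonomic $\cD$-module without self-extensions has constant
arithmetic support: its $p$-supports are the reductions of a single exact
Lagrangian cycle. This is the behavior suggested by Kontsevich's conjecture
that such modules are of motivic-exponential origin. We obtain it from a
theorem on the $p$-curvatures of cohomologically rigid connections with
arbitrary irregular singularities, in any dimension.
\end{abstract}

\maketitle

\section{Introduction}
We begin with the notions from \cite{Ko} which are needed to state the
problem. A \emph{connection} is an algebraic vector bundle with an integrable
connection; nothing is assumed at infinity. We write $e^f$ for $(\cO,d+df)$.

\subsection{The arithmetic support}
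Let $M$ be a holonomic $\cD$-module on a smooth complex algebraic variety $X$
of dimension $n$. Choose a model of $(X,M)$ over a finitely generated ring
$R\subset\C$, and let $v$ be a closed point of $\Spec R$ of residue
characteristic $p$. The crystalline differential operators on $X_v$ form an
Azumaya algebra over the Frobenius twist of $T^*X_v$. The \emph{$p$-cycle} of
$M_v$ is the sum of the components of its support, each counted with its
generic length divided by $p^n$.

The residue field is perfect, so the twist is isomorphic to $T^*X_v$ as a
scheme. We always use this isomorphism to regard the $p$-cycle as a cycle on
$T^*X_v$. By a theorem of T.~Bitoun (\cite{Bi}, see also \cite{VdB}),
\begin{equation}\label{eq:bitoun}
\text{the $p$-cycle is Lagrangian for all $v$ in a dense open subset of
$\Spec R$.}
\end{equation}

As a rule the cycle varies with $v$. For $d+\lambda\,dx/x$ it is the graph of
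$(\lambda-\lambda^{1/p})\,dx/x$. One says that $M$ has \emph{constant
arithmetic support} $L$, where $L$ is a cycle on $T^*X$, if, for a suitable
model, the $p$-cycle of $M_v$ equals $L_v$ for all closed points $v$ of a dense
open subset of $\Spec R$. The module $e^f$ has this property, $L$ being the
graph of $df$. So do Gauss--Manin connections, whose $p$-curvatures are
nilpotent by \cite{Ka1}. Further examples are constructed in \cite{Do}.

\subsection{Modules without self-extensions}
The \emph{motivic-exponential} modules are those obtained from the modules
$e^f$ by direct and inverse images, subquotients and extensions. The
\emph{extended} class allows the functions $x^\lambda$, $\lambda\in\C$, as well.
M.~Kontsevich proposed constancy of the arithmetic support as a
characterization of the first class, and he conjectured the following
(\cite{Ko}; see also \cite{KF}, Conjecture A.1).

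\begin{conj}\label{conj:K}
A holonomic $\cD_X$-module $M$ with $\Ext^1(M,M)=0$ belongs to the extended
motivic-exponential class.
\end{conj}

For irreducible modules on $\mathbb P^1$ this follows from the work of N.~Katz,
D.~Arinkin and C.~Sabbah (\cite{Ka2}, \cite{Ari}, \cite{Sa}), as explained by
A.~Kanel-Belov and T.~Fedorov \cite{KF}, who also settle all curves other than
$\mathbb P^1$. In higher dimension the conjecture contains open cases of
C.~Simpson's conjecture that rigid local systems are motivic \cite{Si1}.

What Simpson's conjecture predicts about $p$-curvatures is known. H.~Esnault and
M.~Groechenig \cite{EG} proved that rigid connections on projective varieties
have nilpotent $p$-curvatures; see \cite{EG2} for logarithmic poles. To our
knowledge the corresponding question for irregular singularities, and for
general holonomic modules, has been open in dimension greater than one. We
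answer it.

\begin{thm}\label{thm:mainD}
Let $M$ be a holonomic $\cD$-module on a smooth variety $X$ such that
$\Ext^1(M,M)=0$. Then $M$, and each of its composition factors, has constant
arithmetic support. On each component of this support the Liouville form is the
differential of a rational function.
\end{thm}

In particular the terms $(\lambda-\lambda^{1/p})\,d\log f$, which the extended
class would permit, do not occur. We do not prove Conjecture \ref{conj:K}
itself. The theorem reduces it to Kontsevich's proposed characterization of
motivic-exponential modules, and proves it when the composition factors have
generic rank one (Corollary \ref{cor:two}).

Theorem \ref{thm:mainD} is deduced from Theorem \ref{thm:main}, which concerns
connections that are rigid with fixed formal type at infinity. The steps of the
argument are as follows.

\subsubsection{}
The hypothesis and the conclusion are unaffected by linear symplectic
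transformations of the Weyl algebra, and a general such transformation turns a
holonomic module into a connection on $\A^n$. The $p$-cycle of a connection is
the sum of the graphs of the eigenforms $\theta_j$ of its $p$-curvature. These
have degree bounded independently of $p$. Following \cite{Ts}, we write $\C$ as
an ultraproduct of fields of positive characteristic, and the $\theta_j$ become
algebraic $1$-forms over $\C$. We must show that they do not depend on how this
is done.

\subsubsection{}
The forms $\theta_j$ are closed. If they were not exact, Hodge theory would
produce a nonzero class in $H^1(\cO)$ of a compactified spectral variety. In
characteristic $p$ such a class deforms the connection. The use of the Picard
variety of a spectral cover is familiar from Higgs bundles \cite{Ara} and from
\cite{BB}. The point here is that the compactification can be chosen so that
the deformation has poles of order bounded independently of $p$. It then passes
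to characteristic zero and contradicts rigidity.

\subsubsection{}
For regular singularities exactness forces $\theta_j=0$. In general it does not
determine the $\theta_j$. We place the connection in an algebraic one-parameter
family along which the exponential factors are multiplied by a function $z$.
For this we use the rescaling of Stokes data introduced by T.~Mochizuki
\cite{Mo1}. Exactness implies that the eigenforms along the family are
$z\theta_j$. They can therefore be read off in the classical limit
$z\to\infty$, where they are given by formal invariants which involve no prime.

\section{Spectral forms and derivations of the ground field}
This section collects the tools for the proof. We refer to Section
\ref{sec:app} for branches, exponential factors and exponents, and for the
rescaling functors. Throughout, $U$ is a smooth irreducible affine variety with
function field $K$.

\subsection{Arithmetic structures on $\C$}
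An \emph{arithmetic structure} consists of a countable family of algebraic
closures $k_v$ of finite fields, an ultrafilter on the index set, and an
isomorphism of $\C$ with the ultraproduct of the $k_v$. ``Almost all $v$''
refers to the ultrafilter. The characteristic $p$ of $k_v$ exceeds any given
bound for almost all $v$.

A finitely generated ring $R\subset\C$ maps to $k_v$ for almost all $v$, and
almost all of the resulting points lie in any given dense open subset of
$\Spec R$. Thus any finite collection of varieties, coherent sheaves, sections
and identities between them has reductions for almost all $v$. Coherent
cohomology of projective varieties commutes with reduction. Conversely, global
sections $s_v$ of the reductions of a \emph{fixed} coherent sheaf on a
projective variety are, for almost all $v$, the reductions of one section $s$
over $\C$. We call $s$ their \emph{limit}. ``Bounded'' will mean bounded
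independently of $v$.

\begin{lemma}\label{lemma:ultra}
Let $R\subset\C$ be finitely generated and let $V$ be a Zariski dense set of
closed points of $\Spec R$. There is an arithmetic structure indexed by $V$ for
which the maps $R\to k_v$ are the residue maps.
\end{lemma}
\begin{proof}
Take an ultrafilter on $V$ containing the traces of all nonempty open sets. Then
$R$ embeds in the ultraproduct, which is an algebraically closed field of the
cardinality of the continuum. It is therefore isomorphic to $\C$ over $R$.
\end{proof}

\subsection{Spectral forms}\label{sub:spectral}
Let $E$ be a connection of rank $r$ over a perfect field of characteristic
$p>r$. The $p$-curvature
$\psi(\partial)=\nabla_\partial^p-\nabla_{\partial^p}$ is $p$-linear in
$\partial$, and its values are commuting horizontal endomorphisms \cite{Ka1}.
The coefficients of $\det(s-\psi(\partial))$ are thus $p$-th powers. Their $p$-th
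roots are the coefficients of a polynomial
\[
\chi(E)=\prod_{j=1}^r(s-\theta_j)\in\Sym(\Omega^1)[s].
\]
Here the $\theta_j$ are $1$-forms defined over a separable extension of the
function field, and the joint eigenvalues of the $\psi(\partial)$ are the
$\theta_j(\partial)^p$. The $p$-cycle of $E$ is the sum of the graphs of the
$\theta_j$. The polynomial $\chi$ commutes with pull-back and is multiplicative
in exact sequences. Tensoring with $e^f$ adds $df$ to each $\theta_j$.

Now let $E$ be a connection on the complex variety $U$, and fix an arithmetic
structure. The operators $\psi(\partial)$ on $E_v$ have poles of order $O(p)$ at
infinity, so the coefficients of $\chi(E_v)$ have bounded poles. Let $\chi(E)$ be
the limit. It factors as $\prod(s-\theta_j)$ over a finite extension of $K$,
because being a product of linear factors is a constructible condition on the
coefficients. We call the $\theta_j$ the \emph{spectral forms} of $E$. They are
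closed by \eqref{eq:bitoun}. A priori they depend on the arithmetic structure.

\subsection{Spectral forms along a divisor}
Let $w$ be a divisorial valuation of $K$. Choose an extension $K_1$, a basis of
$E\otimes K_1$ and functions $f_j$ as in Theorem \ref{thm:TL}, so that the
connection matrix is $\diag(df_j)+\Theta$ with $\Theta$ logarithmic. Enlarge $K_1$
so that the spectral forms are defined over it. Let $\pi$ be a uniformizer and
$\Omega_w$ the lattice of logarithmic forms. Say that two spectral forms are
\emph{linked at $w$} if their difference lies in $\pi\Omega_w$. This equivalence
relation is not affected by finite extensions of the field.

\begin{lemma}\label{lemma:local}
After renumbering the spectral forms, the following hold.
\begin{enumerate}
\item $\theta_j-df_j\in\Omega_w$.
\item If the exponents of $E$ along all branches are rational, then
$\theta_j-df_j$ has no pole at $w$.
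\item Let $c$ be a class of linked spectral forms. For almost all $v$, the
projector onto the sum of the generalized eigenspaces of $\psi$ belonging to $c$
has an integral matrix in the chosen basis.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to prove the statements for almost all reductions, and we may
complete at $w$. Let $d\pi/\pi,dy_2,\dots,dy_n$ be a basis of $\Omega_w$ and
$\partial_1,\dots,\partial_n$ the dual basis. Then $\partial_1^p=\partial_1$ and
$\partial_i^p=0$ for $i>1$.

We claim that a change of basis congruent to $1$ modulo $\pi$ makes the matrix
block diagonal, with one block $df+\Theta_f$ for each distinct value $f$ of the
$f_j$, where $\Theta_f$ is congruent modulo $\pi\Omega_w$ to the corresponding
block of $\Theta$. If the $f_j$ are not all equal, let $m$ be the largest order of
a pole of a difference $f_j-f_k$; we have $0<m<p$. Put $j$ and $k$ in one group
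if the pole of $f_j-f_k$ has order less than $m$. Write the matrix as $D+O$, with
$D$ block diagonal and $O$ off-diagonal for these groups. For an off-diagonal
$H$ and a block diagonal $D'$, the equation $(D+O)(1+H)+dH=(1+H)D'$ reads
\begin{equation}\label{eq:split}
D'=D+(OH)_{\rm diag},\qquad O+DH-HD'+dH+(OH)_{\rm off}=0 .
\end{equation}
On off-diagonal matrices, $H\mapsto[D(\partial_1),H]$ is $\pi^{-m}$ times an
automorphism of the integral lattice. So the $\partial_1$-component of
\eqref{eq:split} has a solution $H\equiv0\pmod{\pi^m}$, found by successive
approximation. In the new basis, the off-diagonal part $B$ of
$\nabla_{\partial_i}$ satisfies $\partial_1B+[D'(\partial_1),B]=0$ by
integrability. Comparing valuations gives $B=0$. Hence all components of
\eqref{eq:split} hold, and $D'\equiv D\pmod{\pi\Omega_w}$. The claim follows by
induction on $m$.

On the block of $f$ we have $\psi(\partial_i)=(\partial_if)^p+\psi_f(\partial_i)$,
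where $\psi_f$ is the $p$-curvature of $d+\Theta_f$. The matrices
$\psi_f(\partial_i)$ are integral, which gives (1). Two spectral forms are
linked exactly when they belong to the same block and the corresponding
eigenvalues of $\psi_f$ agree modulo $\pi$. So the projectors in (3) are
idempotents of the algebras generated by the $\psi_f(\partial_i)$ over the
complete valuation ring, and they are integral.

The splitting above works in characteristic zero as well. Applied on a general
curve transversal to the divisor, it shows that the eigenvalues $\lambda$ of the
residues of the diagonal blocks of $\Theta$ are exponents of $E$. If $C$ is the
residue of $\Theta_f$, then $\psi_f(\partial_1)\equiv C^p-C\pmod\pi$. The residue
of $\theta_j-df_j$ is therefore $\lambda-\lambda^{1/p}$, which is zero for
$\lambda\in\Q$. This proves (2).
\end{proof}

\subsection{Derivations of $\C$}
Suppose that $U$ is defined over a subfield $k\subset\C$, and let $\delta$ be a
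derivation of $\C$ over $k$. It acts on $\cO(U)$. Since $E$ is projective, it
lifts to an operator $\delta_E$ on $E$ which satisfies the Leibniz rule. The
commutator $[\delta_E,\nabla]$ is a closed $1$-form with values in $\End E$. Its
class
\[
\kappa_\delta(E)\in H^1_{dR}(U,\End E)
\]
vanishes if and only if $\delta_E$ can be chosen to commute with $\nabla$.

\begin{lemma}\label{lemma:KS}
\begin{enumerate}
\item The class $\kappa_\delta(E)$ vanishes along a branch if and only if $\delta$
kills the exponents of $E$ along that branch.
\item If $\kappa_\delta(E)=0$, then $\kappa_\delta(N)=0$ for every composition
factor $N$ of $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\gamma^*:\cO(U)\to\C((u))$ be the branch, and let $\delta$ act on
$\C((u))$ coefficientwise. Then $\zeta=\delta\gamma^*-\gamma^*\delta$ is a vector
field along $\gamma$. The operator $\delta_E+\nabla_\zeta$ lifts $\delta$ to
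$\gamma^*E$. As $\nabla$ is flat, its commutator with the connection is
$\gamma^*[\delta_E,\nabla]$. Thus $\gamma^*\kappa_\delta(E)=\kappa_\delta(\gamma^*E)$.

Vanishing of this class is not affected by ramification. We may therefore assume
that $\nabla_{u\partial_u}=u\partial_u+\Lambda$, where $\Lambda$ has diagonal
blocks $uf'+J$, and $J$ is a Jordan block with eigenvalue $\lambda$. The class
vanishes if and only if $\delta\Lambda=uB'+[\Lambda,B]$ has a solution. If all
$\delta\lambda$ are zero, $B=\diag(\delta f)$ is one. Conversely, the constant
term of the trace of a diagonal block of this equation gives $\delta\lambda=0$.

(2) Let $\delta_E$ commute with $\nabla$, and let $\iota_0:N\to E$ be a simple
subconnection. Choose $\delta_N$, put $\kappa=[\delta_N,\nabla]$, and define
$\cO$-linear maps $\iota_{i+1}=\delta_E\iota_i-\iota_i\delta_N$. Let
$F_i=\sum_{a<i}\iota_a(N)$. Differentiating $\nabla\iota_0=\iota_0\nabla$
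repeatedly, we get
\begin{equation}\label{eq:prolong}
\nabla\iota_i\equiv\iota_i\nabla+i\,\iota_{i-1}\kappa
\pmod{\Omega^1\otimes F_{i-1}}.
\end{equation}
So the $F_i$ are subconnections, and $\iota_i$ induces a morphism $N\to E/F_i$.
Let $m\geq1$ be the first index for which this morphism is zero. Then
$\iota_{m-1}$ identifies $N$ with $F_m/F_{m-1}$, and
$\iota_m\equiv\iota_{m-1}b\pmod{F_{m-1}}$ for some $b\in\End_\cO N$. For $i=m$,
formula \eqref{eq:prolong} says that $m\kappa=[\nabla,b]$. Hence
$\kappa_\delta(N)=0$. Finally, $F_m$ is stable under $\delta_E$ and all its factors
are isomorphic to $N$. We conclude by induction, applied to $E/F_m$.
\end{proof}

\section{Holonomic modules without self-extensions}
Here we formulate the theorem on rigid connections and derive Theorem
\ref{thm:mainD} from it. Its proof occupies Section \ref{sec:rigid}.

\subsection{Rigid connections}
Let $\End^0E$ denote the connection of traceless endomorphisms.

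\begin{defn}
A connection $E$ on $U$ is \emph{rigid} if
\begin{itemize}
\item[(R1)] its exponents along every branch are rational;
\item[(R2)] a class in $H^1_{dR}(U,\End^0E)$ which vanishes along every branch
is zero;
\item[(R3)] some positive power of $\det E$ is of the form $e^f$.
\end{itemize}
\end{defn}

On a curve, (R2) is cohomological rigidity in the sense of \cite{Ka2} and
\cite{BE}. If $E$ extends to a connection on a smooth variety $X\supset U$ with
$H^1_{dR}(X,\End^0E)=0$, then (R2) holds, because a class without residues
extends to $X$. We do not assume that $E$ is irreducible.

\begin{thm}\label{thm:main}
Let $N$ be a subquotient, of rank $r$, of a rigid connection on $U$. There are
algebraic functions $S_1,\dots,S_r\in\overline K$ such that
$P=\prod_j(s-dS_j)$ has coefficients in $\Sym\Omega^1(U)$ and, for a model of
$(U,N,P)$ over a finitely generated ring $R$,
\[
\chi(N_v)=P_v
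\]
for all closed points $v$ of a dense open subset of $\Spec R$.
\end{thm}

In other words, the eigenvalues of $\psi(\partial)$ are the $(\partial S_j)^p$.

\subsection{Rationality of the exponents}
The next lemma plays the de Rham and the Betti descriptions against each other,
in the manner of \cite{Si2} and \cite{BW}.

\begin{lemma}\label{lemma:rational}
A connection $E$ on $\A^n$ with $H^1_{dR}(\A^n,\End E)=0$ is rigid.
\end{lemma}
\begin{proof}
Conditions (R2) and (R3) are clear. Let $\lambda$ be an exponent of $E$ along a
branch. By Lemma \ref{lemma:KS}(1) every derivation of $\C$ kills $\lambda$, so
$\lambda\in\overline\Q$. For $g\in\Aut(\C)$, the connection $\sigma_{1,g}E$ of
Proposition \ref{prop:rescale} has no self-extensions either, so its exponents
are algebraic too. Hence $g(e^{2\pi i\lambda})$ lies in the countable set
$\exp(2\pi i\overline\Q)$ for every $g$. It follows that $e^{2\pi i\lambda}$ is
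algebraic. By the Gelfond--Schneider theorem, $\lambda\in\Q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mainD}}
By the Jouanolou--Thomason lemma \cite{We} there is a torsor $a:X_1\to X$ under
a vector bundle with $X_1$ affine. Choose a closed embedding $i:X_1\to\A^n$. The
exact functor $i_+a^*$ preserves $\Ext^1$. For $a^*$ this holds because the fibers
are affine spaces, and for $i_+$ by Kashiwara's equivalence. Thus $M_1=i_+a^*M$
is a holonomic module over the Weyl algebra without self-extensions.

The characteristic variety of $M_1$ for the Bernstein filtration is a cone of
dimension $n$ in $\C^{2n}$. The group $Sp_{2n}(\C)$ is transitive on
$\mathbb P^{2n-1}$, so a general translate of this cone meets $\{x=0\}$ only at
the origin. Let $E$ be the twist of $M_1$ by such a general $g\in Sp_{2n}(\C)$.
Then $E$ is finitely generated over $\C[x]$, so it is a connection on $\A^n$. It
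has no self-extensions, and is rigid by Lemma \ref{lemma:rational}. Every
subquotient of $M$ gives a subquotient of $E$. By Theorem \ref{thm:main} the
latter has constant arithmetic support, namely the sum of the graphs of the
$dS_j$.

It remains to follow the $p$-cycles. For $p>2$ the generators $z_k$ of the Weyl
algebra satisfy $(\sum g_{jk}z_k)^p=\sum g_{jk}^pz_k^p$. So twisting by $g$ moves
the $p$-cycle by the reduction of a fixed linear symplectic map. Let
$W\subset T^*\A^n$ consist of the covectors at points of $X_1$ whose restrictions
to $X_1$ come from $X$, and let $q:W\to T^*X$ be the natural smooth surjection.
In \'etale coordinates, $i_+a^*$ is the exterior product with copies of $\cO$ and
of the delta module on the line. Their $p$-cycles are the zero section and a
cotangent fiber, with multiplicity one. Hence $i_+a^*$ acts on $p$-cycles by
$q^*$.

Being a pull-back under $q$ is a constructible condition on a cycle, and $q^*$ is
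injective. So constancy descends to $X$. Finally, $g$ changes the Liouville form
by the differential of a quadratic function, and $q$ respects the Liouville
forms. So on each component the Liouville form has an algebraic primitive.
Taking a trace, we obtain a rational one. \qed

\subsection{Two consequences}
\begin{cor}\label{cor:two}
Let $N$ be a subquotient of a rigid connection, or the connection which a
composition factor of a module as in Theorem \ref{thm:mainD} defines on a smooth
dense affine open subset of its support.
\begin{enumerate}
\item If $N$ has regular singularities, its $p$-curvature is nilpotent at all
closed points of a dense open subset of $\Spec R$.
\item If $N$ has rank one, it is the tensor product of some $e^f$ with a
connection of finite order.
\end{enumerate}
In particular, Conjecture \ref{conj:K} holds, in any dimension, for modules whose
composition factors have generic rank one on their supports.
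\end{cor}
\begin{proof}
In both situations the spectral forms of $N$ are constant, of the form $dS_j$.
In case (1) they are logarithmic at every divisorial valuation, by Lemma
\ref{lemma:local}(1). So the $S_j$ have no poles, and $dS_j=0$.

In case (2) we may take $S_1$ to be a regular function $f$. The $p$-curvature of
$N\otimes e^{-f}$ then vanishes on a dense open subset of $\Spec R$. A rank one
connection with this property has finite order (\cite{CC}, \cite{An}). The
corresponding simple module is thus a subquotient of the direct image of $e^f$
from a finite \'etale cover.
\end{proof}

\section{The $p$-curvature of rigid connections}\label{sec:rigid}

\subsection{Exactness of the spectral forms}
\begin{prop}\label{prop:exact}
Let $E$ be a rigid connection on $U$. For every arithmetic structure, the
spectral forms of $E$ are differentials of algebraic functions.
\end{prop}
\begin{proof}
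Let $r$ be the rank of $E$. We let $\theta$ run over the distinct spectral forms,
and write $r_\theta$ for their multiplicities. Choose a finite Galois extension
$K'/K$, with group $\Gamma$, over which they are defined. Let $Y$ be a smooth
projective $\Gamma$-equivariant model of $K'$ which maps to a projective closure
of $U$. Let $\rho:Y^\circ\to U$ be the part over $U$. Its complement $D$ is a
divisor. Each $\theta$ is a regular section of $\rho^*\Omega^1_U$, since $\chi(E)$
has regular coefficients.

For $\theta\neq\theta'$, define a closed subset $Z_{\theta\theta'}\subset Y$ as
follows. It is the union of the closure of the zero set of the section
$\theta-\theta'$ of $\rho^*\Omega^1_U$, and of those components of $D$ at which
$\theta$ and $\theta'$ are linked.

\smallskip
\emph{Step 1: holomorphic forms.} By (R1) and Lemma \ref{lemma:local}(2), the
closed form $\theta$ has no periods around the components of $D$. Its class
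therefore comes from a unique class in $H^1(Y,\C)$. Write the latter as
$[\alpha_\theta+\overline{\beta_\theta}]$, with $\alpha_\theta$, $\beta_\theta$
holomorphic $1$-forms on $Y$. We must show that all these forms vanish.

Let $Z$ be a resolution of a component of $Z_{\theta\theta'}$. The form
$\theta-\theta'$ is regular near a general point of this component and restricts
to zero on it. On the open set where it is regular it represents the difference
of the two classes, because $H^1$ of a smooth variety injects into $H^1$ of any
dense open subset. For the same reason this difference vanishes in $H^1(Z,\C)$.
By Hodge theory, $\alpha_\theta=\alpha_{\theta'}$ and
$\beta_\theta=\beta_{\theta'}$ on $Z$.

Suppose that one of the families $(\alpha_\theta)$, $(\beta_\theta)$ is nonzero,
and call it $(\eta_\theta)$. It is $\Gamma$-equivariant. By (R3) the form
$\sum r_\theta\theta$ is exact, so
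\begin{equation}\label{eq:trace0}
\sum r_\theta\eta_\theta=0 .
\end{equation}

Let $\cI$ be the sheaf on $Y^{\rm an}$ of locally constant tuples $(c_\theta)$
such that $c_\theta=c_{\theta'}$ at the points of $Z_{\theta\theta'}$. Around each
$y\in Y$ choose a small ball whose intersection with each $Z_{\theta\theta'}$ is
either empty, or connected and contains $y$. Let $F_{y,\theta}$ be the primitive
of $\eta_\theta$ on this ball which vanishes at $y$. Then
$F_{y,\theta}=F_{y,\theta'}$ on $Z_{\theta\theta'}$. So the differences
$F_y-F_{y'}$ form a cocycle with values in $\cI$, and so do their complex
conjugates. This gives a class in $H^1(Y^{\rm an},\cI)$ whose components in
$H^1(Y,\C)$ are the $[\overline{\eta_\theta}]$.

\smallskip
\emph{Step 2: a coherent sheaf.} Let $\mathfrak m_\theta$ be the kernel of the
evaluation $\ev_\theta:\Sym_{K'}(K'\otimes T_U)\to K'$ at $\theta$, and put
\[
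\cB=\Sym_{K'}(K'\otimes T_U)\Big/\prod\mathfrak m_\theta^{r_\theta}.
\]
Let $e_\theta$ be the primitive idempotents of this finite $K'$-algebra. For
almost all $v$ there is a $\Gamma$-equivariant ring homomorphism
\[
\Psi:\cB_v\to\End(E_v\otimes K'_v),\qquad
f\mapsto f^p,\quad\partial\mapsto\psi(\partial).
\]
Its image consists of horizontal endomorphisms, and the $\Psi(e_\theta)$ are the
spectral projectors.

Let $\cZ\subset\cB$ be the coherent $\cO_{Y^\circ}$-algebra generated by $T_U$.
Its spectrum is the union of the graphs of the $\theta$. Fix a transcendence
basis of $K$, and let $\xi^I$ be the monomials of degree less than $r$ in the
corresponding partial derivatives. They span $\cB$. For a component $w$ of $D$,
with local ring $\cO_w$ and uniformizer $\pi$, put
\[
\cA_w=\sum_c\cO_w\,e_c+\pi^l\sum_I\cO_w\,\xi^I,
\qquad e_c=\sum_{\theta\in c}e_\theta ,
\]
where $c$ runs over the classes of forms linked at $w$. Choose $l$, the same for
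all $w$, so large that $\ev_\theta(\cA_w)\subset\cO_w$, and that $\Psi(\pi^l\xi^I)$
has no pole at $w$. The latter is possible because $\Psi(\xi^I)$ has a pole of
order $O(p)$, while $\Psi(\pi^l)=\pi^{lp}$. By Lemma \ref{lemma:local}(3), the
$\Psi(e_c)$ are integral in a basis which is defined over $\C$. Consequently,
\begin{equation}\label{eq:bounded}
\text{the elements of $\Psi(\cA_w)$ have bounded poles at $w$.}
\end{equation}

Let $\cA$ be the sheaf on $Y$ of those elements of $\cB$ which lie in $\cZ$ over
$Y^\circ$, and in $\cA_w$ at each component $w$ of $D$. It is a quasi-coherent
subsheaf of a coherent reflexive sheaf, hence coherent. It is
$\Gamma$-equivariant, and $\ev_\theta$ maps it to $\cO_Y$.

For a constant tuple $(c_\theta)$, the element $\sum c_\theta e_\theta$ is a
section of $\cA$ outside the union of the $Z_{\theta\theta'}$ with
$c_\theta\neq c_{\theta'}$. Indeed, on that open set the graphs with different
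$c_\theta$ are disjoint over $Y^\circ$, and are not linked at any component of
$D$. This defines a map $\cI\to\cA^{\rm an}$. By Step 1, GAGA and averaging, there
is a class $a\in H^1(Y,\cA)^\Gamma$ with
\[
\ev_\theta(a)=[\overline{\eta_\theta}]\in H^1(Y,\cO_Y).
\]
Represent $a$ by an invariant cocycle $(a_{\mu\nu})$ on a finite cover of $Y$ by
$\Gamma$-stable affine open sets $Y_\mu$.

\smallskip
\emph{Step 3: a deformation of $E$.} Realize $\End^0E$ as a direct summand of a
free $\cO_U$-module, and use this to measure poles. For almost all $v$, let
$g_{\mu\nu}$ be the traceless part of $\Psi(a_{\mu\nu})$. This is an invariant
cocycle of horizontal endomorphisms. They are regular over $Y_v^\circ$, and by
\eqref{eq:bounded} their poles along $D_v$ have order at most some fixed $m$.

The quotient $Y^\circ/\Gamma$ has rational singularities, and is proper and
birational over the smooth affine variety $U$. So
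$H^1(Y^\circ,\cO)^\Gamma=0$. Hence $H^1(Y,\cO(mD))^\Gamma$ maps to zero in
$H^1(Y,\cO(m'D))$ for some $m'$, and the same holds for almost all $v$. It follows
that
\[
g_{\mu\nu}=h_\mu-h_\nu ,
\]
where the $h_\mu$ are invariant sections of $\rho^*\End^0E_v$ with bounded poles
along $D_v$. The forms $\nabla h_\mu$ glue to a closed invariant form $\omega_v$
with bounded poles. Let $\omega$ be the limit. Being invariant and regular on
$Y^\circ$, it is a closed $1$-form on $U$ with values in $\End^0E$.

We claim that the class of $\omega$ vanishes along every branch $\gamma$. After
ramification $\gamma$ lifts to $Y^\circ$, and its center lies in some $Y_\mu$. Then
$\gamma_v^*\omega_v=\nabla(\gamma_v^*h_\mu)$, and the Laurent series
$\gamma_v^*h_\mu$ have bounded poles. Each coefficient of this equation involves
only a fixed finite set of their coefficients. So the coefficientwise limit is a
Laurent series $h$ over $\C$ with $\gamma^*\omega=\nabla h$, as claimed.

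By (R2), $\omega=\nabla B$ for a section $B$ of $\End^0E$ on $U$. Replacing $h_\mu$
by $h_\mu-B_v$, we may assume that the $h_\mu$ are \emph{horizontal}. Their poles
are still bounded.

\smallskip
\emph{Step 4: traces.} A horizontal endomorphism commutes with $\psi$. The
function $\tr(h_\mu\Psi(e_\theta))$ is therefore a sum of eigenvalues of $h_\mu$.
So it is regular over $Y_v^\circ$ and has bounded poles along $D_v$. Its
differential is zero, so it is a $p$-th power $b_\mu^p$. Once $p$ exceeds the
bound, $b_\mu$ is regular on all of $(Y_\mu)_v$. On the other hand,
\[
\tr\bigl(g_{\mu\nu}\Psi(e_\theta)\bigr)=
r_\theta\Bigl(\ev_\theta(a_{\mu\nu})
-\frac1r\sum_{\theta'}r_{\theta'}\ev_{\theta'}(a_{\mu\nu})\Bigr)^p .
\]
The cocycle in parentheses is thus the coboundary of $(b_\mu/r_\theta)$. By
\eqref{eq:trace0} its class is the reduction of $[\overline{\eta_\theta}]$. Hence
$[\overline{\eta_\theta}]=0$ in $H^1(Y,\cO_Y)$, and $\eta_\theta=0$ for all
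$\theta$. This is a contradiction.

So each $\theta$ has zero class in $H^1(Y^\circ,\C)$. By Grothendieck's comparison
theorem it is the differential of a regular function on $Y^\circ$.
\end{proof}

\begin{remark}\label{rem:curves}
Every curve mapping to $U$ has a finite cover which lifts to $Y^\circ$. So the
conclusion also holds for the pull-back of any subquotient of $E$ to any curve.
\end{remark}

\subsection{A one-parameter family}
Since $\chi$ is multiplicative, it suffices to prove Theorem \ref{thm:main} when
$N$ is a composition factor of a rigid connection $E$. Fix a countable
algebraically closed field $k\subset\C$ over which $U$ and $N$ are defined. Along
a branch defined over $k$, the exponential factors of $N$ have coefficients
in $k$.

\begin{prop}\label{prop:family}
There are a smooth irreducible affine curve $T$, a point $\tau_0\in T$, a
nonconstant invertible function $z$ on $T$ with $z(\tau_0)=1$, and a connection
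$\cN$ on $U\times T$ with $\cN_{\tau_0}\cong N$, such that for all but countably
many $\tau\in T$:
\begin{enumerate}
\item $\cN_\tau$ is a subquotient of a rigid connection;
\item along each branch defined over $k$, the exponential factors of $\cN_\tau$
are those of $N$ multiplied by $z(\tau)$.
\end{enumerate}
\end{prop}
\begin{proof}
By Proposition \ref{prop:rescale}, the functors $\sigma_c$ preserve rigidity. For
(R2), note that a class in $H^1_{dR}(U,\End^0E)$ is an extension of $\cO$ by
$\End^0E$, and that it vanishes along a branch exactly when the extension splits
formally there. Rigidity is also preserved by conjugation by $\Aut(\C/k)$.

Choose a real number $t>0$ which is transcendental over $k$. The connection
$\sigma_tN$ is defined over a finitely generated extension of $k(t)$. Complete $t$
to a transcendence basis $t,t_1,\dots,t_m$ of this extension over $k$, and let $k'$
be the algebraic closure of $k(t_1,\dots,t_m)$. Then $\sigma_tN$ is defined over a
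finite extension $L$ of $k'(t)$.

Let $\delta$ be a derivation of $\C$ over $k'$ with $\delta t=1$. The traceless
part of $\kappa_\delta(\sigma_tE)$ vanishes by (R1), (R2) and Lemma
\ref{lemma:KS}(1). Its trace vanishes by (R3), because
$\kappa_\delta(e^f)=[d\delta f]=0$. By Lemma \ref{lemma:KS}(2),
$\kappa_\delta(\sigma_tN)=0$. De Rham cohomology commutes with extension of the
ground field, so this class already vanishes over $L$.

Thus $\partial/\partial t$ acts on the model of $\sigma_tN$ over $L$ and commutes
with $\nabla$. Spreading out, we obtain a curve $T$ over $k'$ with function field
$L$ and a connection $\cN'$ on $U\times T$. The inclusion $L\subset\C$ is a point
$\tau_0\in T(\C)$, and $\cN'_{\tau_0}=\sigma_tN$. Write $\mathbf t$ for $t$ regarded
as a function on $T$; we may assume that it is invertible. Every
$\tau\notin T(k')$ is conjugate to $\tau_0$ under $\Aut(\C/k')$. So $\cN'_\tau$
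satisfies (1), and satisfies (2) with the multiplier $\mathbf t(\tau)$.

Now put $\cN=\sigma_{1/t}\,\cN'$ and $z=\mathbf t/t$. Rescaling commutes with
restriction to the fibers, so these have the required properties.
\end{proof}

No arithmetic structure was used in this construction.

\subsection{Variation of the spectral forms}
The argument below is of a kind familiar from Whitham theory \cite{Kr}: an exact
form on a varying cover of a curve cannot move if its polar parts are fixed.

\begin{prop}\label{prop:linear}
Fix an arithmetic structure, and let $\theta_1,\dots,\theta_r$ be the spectral
forms of $N$. The restrictions of the spectral forms of $\cN$ to the directions
of $U$ are $z\theta_1,\dots,z\theta_r$.
\end{prop}
\begin{proof}
Let $\sum_i c_is^{r-i}$ be the restriction of $\chi(\cN)$ to the directions of
$U$. Its value at $\tau$ is $\chi(\cN_\tau)$. We must show that $c_i/z^i$ is
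independent of $\tau$. Tangent vectors defined over $k$ are Zariski dense, so it
is enough to do this after pull-back to each smooth curve $C\to U$ defined
over $k$.

Let $k_1\supset k$ be a countable algebraically closed field over which $T$, $z$
and the $c_i$ are defined. Choose $\tau\notin T(k_1)$ for which (1) and (2) of
Proposition \ref{prop:family} hold, and a derivation $\delta$ of $\C$ over $k_1$
with $\delta(z(\tau))=1$. Extend $\delta$ to the algebraic closure of $\C(C)$ so
that it kills $k(C)$. It then acts on $1$-forms and commutes with $d$. As $\tau$
is a generic point over $k_1$, it suffices to show that
$\delta(\theta/z(\tau))=0$ for each spectral form $\theta$ of $\cN_\tau|_C$.

By Remark \ref{rem:curves}, $\theta/z(\tau)=dG$ for an algebraic function $G$ on
$C$. We claim that the algebraic function $\delta G$ has no poles.

Consider first a point $y\in C$. Choose $x\in k(C)$ which is \'etale at $y$, and
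put $u=x-x(y)$. Expand $G$ in any of its Puiseux series in $u$. The polynomial
$\chi(\cN_\tau)$ has regular coefficients, so $\partial_uG$ has no pole, and
neither does $G$. The derivation $\delta$ acts on these expansions as
$\delta_0-\delta(x(y))\,\partial_u$, where $\delta_0$ acts on the coefficients.
Indeed, this derivation extends $\delta$ on $\C$ and kills $x$. So $\delta G$ has no
pole over $y$.

A point $y$ at infinity of $C$ is defined over $k$. Take a local parameter
$u\in k(C)$, so that $\delta$ acts on expansions coefficientwise. By Lemma
\ref{lemma:local}(1) and Proposition \ref{prop:family}(2), there is an exponential
factor $f$ of $N$ such that $d(G-f)$ is logarithmic. Then $G-f$ has no pole. Since
$\delta f=0$, the function $\delta G$ has no pole over $y$.

Therefore $\delta G$ is constant, and $\delta(dG)=d(\delta G)=0$.
\end{proof}

\subsection{The classical limit: proof of Theorem \ref{thm:main}}
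Embed an algebraic closure of $\C(U\times T)$, over $K(z)$, in the field of
Puiseux series in $1/z$ with coefficients in $\overline K$. The induced valuation
belongs to a divisor $U\times\{\tau_\infty\}$, where $\tau_\infty$ is a pole of
$z$. Apply Theorem \ref{thm:TL} to $\cN$ at this valuation. We obtain Puiseux
series $f_1,\dots,f_r$. Define $S_j\in\overline K$ to be the coefficient of $z$ in
$f_j$, and put $P=\prod(s-dS_j)$. These objects do not depend on an arithmetic
structure.

Now choose any arithmetic structure. Derivations of $K$ act on Puiseux series
coefficientwise, so they are logarithmic at our valuation. By Lemma
\ref{lemma:local}(1) and Proposition \ref{prop:linear}, after renumbering,
\[
z\theta_j=d_Uf_j+O(1)\qquad(z\to\infty).
\]
The forms $\theta_j$ are defined over $\overline K$. Comparing the coefficients of
$z$ gives $\theta_j=dS_j$. Hence $\chi(N)=P$ for \emph{every} arithmetic
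structure. In particular $P$ has coefficients in $\Sym\Omega^1(U)$.

Take a model of $(U,N,P)$ over $R$, and let $V$ be the set of closed points $v$ with
$\chi(N_v)\neq P_v$. If $V$ were Zariski dense, Lemma \ref{lemma:ultra} would give
an arithmetic structure with $\chi(N)\neq P$. So $V$ lies in a proper closed
subset of $\Spec R$. \qed

\section{Appendix: Review of irregular connections}\label{sec:app}
We fix terminology and state the results on irregular singularities which were
used above.

\subsection{Formal structure}
A \emph{branch} of $U$ consists of a smooth curve $C$, a morphism $C\to U$, and a
point at infinity of $C$. It gives a map $\gamma:\Spec\C((u))\to U$. A de Rham
class \emph{vanishes along the branch} if its pull-back to $\C((u))$ is zero.

By the Turrittin--Levelt theorem, after $u$ is replaced by one of its roots,
\[
\gamma^*E=\bigoplus_f e^f\otimes E_f ,
\]
where $f\in u^{-1}\C[u^{-1}]$ and $E_f$ has connection matrix $C_f\,du/u$ with
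$C_f$ constant. The $f$ are the \emph{exponential factors}, and the eigenvalues
of the $C_f$ are the \emph{exponents}. Whether the exponents are rational, or
algebraic, does not depend on the choices.

For a divisorial valuation $w$ of a function field, with valuation ring $\cO_w$ and
uniformizer $\pi$, let $\Omega_w$ be the $\cO_w$-module generated by $d\pi/\pi$ and
$d\cO_w$. The theorem has the following form in several variables (see \cite{Ke},
Section 2).

\begin{thm}\label{thm:TL}
Let $E$ be a connection on $U$ and $w$ a divisorial valuation of $K$, extended to
$\overline K$. Over some finite extension $K_1$ of $K$ there is a basis in which
the connection matrix is $\diag(df_1,\dots,df_r)+\Theta$, where $\Theta$ has entries
in $\Omega_w$, and each difference $f_j-f_k$ either is zero or has a pole. If $E$
has regular singularities, one may take all $f_j=0$.
\end{thm}

The result is usually stated over the completion. To pass to $K_1$, approximate
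the basis and the $f_j$ to a sufficiently high order; this changes only $\Theta$.
The normal form persists over any further finite extension.

\subsection{Rescaling and conjugation of Stokes data}
We use two theorems about a complex manifold $X$.

A.~D'Agnolo and M.~Kashiwara \cite{DK} embed the bounded derived category of
holonomic $\cD_X$-modules, by a fully faithful contravariant functor $\Sol^E$, in
the category of $\mathbb R$-constructible enhanced ind-sheaves. The latter are
ind-sheaves of $\C$-vector spaces with one additional real variable. The functor
commutes with inverse images and tensor products, and sends $e^f$ to the
exponential object attached to $\operatorname{Re}f$.

By Mochizuki's curve test \cite{Mo2}, an $\mathbb R$-constructible enhanced
ind-sheaf lies in the essential image of $\Sol^E$ if and only if its inverse image
under every holomorphic map from a disc does.

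The next proposition is a formal consequence. The functor $\sigma_c$ is the
deformation of \cite{Mo1}.

\begin{prop}\label{prop:rescale}
Let $c>0$ be real and let $g\in\Aut(\C)$. For every smooth variety $U$ there is an
exact, $g$-semilinear tensor autoequivalence $\sigma_{c,g}$ of the category of
connections on $U$, with the following properties.
\begin{enumerate}
\item It commutes with pull-backs and sends $e^f$ to $e^{cf}$.
\item The functor $\sigma_c=\sigma_{c,{\rm id}}$ is inverse to $\sigma_{1/c}$.
\item If $E$ has the decomposition $\bigoplus e^f\otimes E_f$ along a branch, then
$\sigma_{c,g}E$ has the decomposition $\bigoplus e^{cf}\otimes E_f^g$, functorially
in $E$. Here the monodromy of $E_f^g$ is obtained from that of $E_f$ by
applying $g$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a smooth projective compactification $X$ of $U$ whose boundary is a
divisor. By \cite{Ma} and GAGA, connections on $U$ are the same as meromorphic
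connections on $X$ with poles on the boundary.

Multiply the additional real variable by $c$, and twist the scalars by $g$. This is
a tensor autoequivalence of the category of $\mathbb R$-constructible enhanced
ind-sheaves. It commutes with inverse images, and takes the exponential object of
$\operatorname{Re}f$ to that of $\operatorname{Re}cf$. On a disc, the essential
image of $\Sol^E$ is described by sectorial decompositions into exponential
objects, that is, by Stokes-filtered local systems. It is therefore preserved:
the indices of the Stokes filtration are multiplied by $c$, and the local system
is conjugated by $g$. By the curve test the essential image on $X$ is preserved.

Meromorphic connections correspond to those objects of the essential image which
are local systems on $U$ extended by zero, and this condition is preserved as well.
This defines $\sigma_{c,g}$. Properties (1) and (2) follow, since any morphism
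extends to suitable compactifications. Property (3) holds because the formal
decomposition is given by the associated graded of the Stokes filtration.
\end{proof}

\begin{thebibliography}{VdB}

\bibitem[An]{An} Y.~Andr\'e, \emph{Sur la conjecture des $p$-courbures de
Grothendieck--Katz et un probl\`eme de Dwork}, in: Geometric aspects of Dwork
theory, de Gruyter, 2004.

\bibitem[Ara]{Ara} D.~Arapura, \emph{Higgs bundles, integrability, and holomorphic
forms}, in: Motives, polylogarithms and Hodge theory II, International Press,
2002.

\bibitem[Ari]{Ari} D.~Arinkin, \emph{Rigid irregular connections on $\mathbb P^1$},
Compos. Math. 146 (2010).

\bibitem[BB]{BB} R.~Bezrukavnikov, A.~Braverman, \emph{Geometric Langlands
correspondence for $\cD$-modules in prime characteristic: the $GL(n)$ case}, Pure
Appl. Math. Q. 3 (2007).

\bibitem[Bi]{Bi} T.~Bitoun, \emph{On the $p$-supports of a holonomic
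$\cD$-module}, Invent. Math. 215 (2019); arXiv:1012.4081.

\bibitem[BE]{BE} S.~Bloch, H.~Esnault, \emph{Local Fourier transforms and rigidity
for $\cD$-modules}, Asian J. Math. 8 (2004).

\bibitem[BW]{BW} N.~Budur, B.~Wang, \emph{Absolute sets and the decomposition
theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[CC]{CC} D.~V.~Chudnovsky, G.~V.~Chudnovsky, \emph{Applications of Pad\'e
approximations to the Grothendieck conjecture on linear differential equations},
Lecture Notes in Math. 1135, Springer, 1985.

\bibitem[DK]{DK} A.~D'Agnolo, M.~Kashiwara, \emph{Riemann--Hilbert correspondence
for holonomic $\cD$-modules}, Publ. Math. IH\'ES 123 (2016).

\bibitem[Do]{Do} C.~Dodd, \emph{The $p$-cycle of holonomic $\cD$-modules and
quantization of exact algebraic Lagrangians}, arXiv:1510.05734.

\bibitem[EG]{EG} H.~Esnault, M.~Groechenig, \emph{Rigid connections and
$F$-isocrystals}, Acta Math. 225 (2020).

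\bibitem[EG2]{EG2} H.~Esnault, M.~Groechenig, \emph{Cristallinity of rigid flat
connections revisited}, preprint, 2023.

\bibitem[KF]{KF} A.~Kanel-Belov, T.~Fedorov, \emph{The generalized Dixmier
conjecture and the two-dimensional Jacobian conjecture}, arXiv:2610.33919.

\bibitem[Ka1]{Ka1} N.~Katz, \emph{Nilpotent connections and the monodromy theorem:
applications of a result of Turrittin}, Publ. Math. IH\'ES 39 (1970).

\bibitem[Ka2]{Ka2} N.~Katz, \emph{Rigid local systems}, Ann. of Math. Studies 139,
Princeton, 1996.

\bibitem[Ke]{Ke} K.~Kedlaya, \emph{Good formal structures for flat meromorphic
connections, I: surfaces}, Duke Math. J. 154 (2010).

\bibitem[Ko]{Ko} M.~Kontsevich, \emph{Holonomic $\cD$-modules and positive
characteristic}, Jpn. J. Math. 4 (2009); arXiv:1010.2908.

\bibitem[Kr]{Kr} I.~Krichever, \emph{The $\tau$-function of the universal Whitham
hierarchy, matrix models and topological field theories}, Comm. Pure Appl. Math.
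47 (1994).

\bibitem[Ma]{Ma} B.~Malgrange, \emph{Connexions m\'eromorphes II: le r\'eseau
canonique}, Invent. Math. 124 (1996).

\bibitem[Mo1]{Mo1} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor
$D$-modules}, Ast\'erisque 340 (2011).

\bibitem[Mo2]{Mo2} T.~Mochizuki, \emph{Curve test for enhanced ind-sheaves and
holonomic $D$-modules, I, II}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem[Sa]{Sa} C.~Sabbah, \emph{Remarks on rigid irreducible meromorphic
connections on the projective line}, preprint.

\bibitem[Si1]{Si1} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math.
IH\'ES 75 (1992).

\bibitem[Si2]{Si2} C.~Simpson, \emph{Subspaces of moduli spaces of rank one local
systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 26 (1993).

\bibitem[Ts]{Ts} Y.~Tsuchimoto, \emph{Endomorphisms of Weyl algebra and
$p$-curvatures}, Osaka J. Math. 42 (2005).

\bibitem[VdB]{VdB} M.~Van den Bergh, \emph{On involutivity of $p$-support}, Int.
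Math. Res. Not. (2015); arXiv:1309.6677.

\bibitem[We]{We} C.~Weibel, \emph{Homotopy algebraic $K$-theory}, Contemp. Math. 83,
Amer. Math. Soc., 1989.

\end{thebibliography}

\end{document}
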